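\documentclass{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{reminder}[theorem]{Reminder}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fraku}{\mathfrak{u}}
\newcommand{\ol}{\overline}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pic}{Pic}
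\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\IH}{IH}

\begin{document}

\title[Pseudoconcave threefolds in moduli spaces of curves and purity]
{Pseudoconcave threefolds in moduli spaces of curves and purity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{14H10, 14D07, 32F10, 32S35, 57K20}

\begin{abstract}
We show that in genus at least four every torsion-free finite index subgroup of the mapping class group is the fundamental group of the regular locus of a compact Moishezon threefold with isolated singularities. This regular locus is a closed subvariety of the corresponding cover of the moduli space of curves. We deduce that the second cohomology of every finite index subgroup, with coefficients in any polarizable variation of Hodge structure with quasi-unipotent local monodromy, is pure. Kabanov had proved this for the full mapping class group with symplectic coefficients in genus at least six. Both of our statements fail in genus three.
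\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A classical way of transferring the Hodge theory of compact K\"ahler manifolds to a non-compact moduli space is to cut a projective compactification by general hypersurfaces. If the boundary has codimension at least three, one arrives at a complete surface with the same fundamental group. This is how Toledo \cite{Tol90} showed that most non-uniform lattices of Hermitian type are K\"ahler groups. For the moduli space $M_g$ of smooth curves of genus $g\geq 3$ the method narrowly fails, because the curves with an elliptic tail form a stratum of codimension two in the Satake compactification. Complete subvarieties of $M_g$ and K\"ahler-like properties of the mapping class group $\Mod_g$ have been investigated by many authors, see for instance \cite{Dia84}, \cite[Ch.~2]{HM98}, \cite{Hai97}, \cite{Kab98}, \cite{Far06}, \cite{Vel07} and \cite{Hai15}.

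Here we are concerned with the \emph{purity problem}: is the mixed Hodge structure on the second cohomology of $\Mod_g$, with coefficients in a variation of Hodge structure of weight $w$, pure of weight $w+2$, as it would be on a compact K\"ahler manifold? For the variations associated with representations of $\Sp_{2g}$, Kabanov \cite{Kab98} gave a positive answer when $g\geq 6$, while for $3\leq g\leq 5$ he could only bound the weights. His theorem was the Hodge-theoretic input for Hain's quadratic presentation of the Torelli Lie algebra \cite{Hai97}. By explicit computation, Hain \cite{Hai15} later showed that the presentation is also quadratic in genus four and five. In genus three he found cubic relations, so that purity fails and $\Mod_3$ is not a K\"ahler group. These arguments depend on the representation theory of the symplectic group and on the knowledge of low degree cohomology groups of $\Mod_g$. They therefore do not apply to arbitrary finite index subgroups, or to other coefficients such as Prym or quantum representations.

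We solve the purity problem in this generality by a geometric argument. Instead of avoiding the boundary, we cut only down to dimension three and prove that the whole boundary of the resulting threefold can be contracted to points, provided that one leaves the category of projective varieties.

Let us fix the setting. All varieties are defined over $\bC$. If $\Gamma\subset\Mod_g$ is a torsion-free subgroup of finite index and $\cT_g$ denotes Teichm\"uller space, then $M_\Gamma:=\cT_g/\Gamma$ is a smooth quasi-projective variety, finite over $M_g$, and a classifying space for $\Gamma$. By a \emph{variation of weight $w$} we mean a polarizable variation of rational or real Hodge structure of weight $w$ with quasi-unipotent local monodromy at infinity. The last condition is automatic for integral variations. For such a variation $\bV$ on $M_\Gamma$, the groups $H^k(\Gamma,\bV)=H^k(M_\Gamma,\bV)$ carry natural mixed Hodge structures. If $\Gamma$ has torsion, we regard $M_\Gamma$ as an orbifold, and $H^k(\Gamma,\bV)$ as the $\Gamma/\Gamma'$-invariant part of $H^k(\Gamma',\bV)$ for a torsion-free normal subgroup $\Gamma'$ of finite index.

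Our main result reads as follows.

\begin{theorem}
\label{thm:intro}
Let $g\geq 4$ and let $\Gamma\subset \Mod_g$ be a subgroup of finite index.
\begin{enumerate}
\item If $\Gamma$ is torsion-free, then through a general point of $M_\Gamma$ there passes a smooth closed subvariety $W\subset M_\Gamma$ of dimension three with the following properties. The inclusion induces an isomorphism $\pi_1(W)\cong\Gamma$, we have $\pi_2(W)=0$, and $W$ is the regular locus of a normal compact Moishezon space $X$ with finitely many singular points.
\item For every variation $\bV$ of weight $w$ on $M_\Gamma$ and every $k\leq 2$, the mixed Hodge structure on $H^k(\Gamma,\bV)$ is pure of weight $w+k$.
\end{enumerate}
\end{theorem}

Being the complement of a finite set in a compact complex space, $W$ is strongly pseudoconcave. The second part of the theorem gives quadratic presentations without any computation of relations.

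\begin{cor}
\label{cor:intro}
Let $g\geq 4$ and let $\Gamma\subset\Mod_g$ be torsion-free of finite index. Then $\Gamma$ is $1$-formal. Moreover, let $\bV$ be a polarized integral variation on $M_\Gamma$ whose monodromy is Zariski dense in the automorphism group $R$ of the polarized fibre. Then the complexified Lie algebra of the prounipotent radical of the completion of $\Gamma$ relative to $R$ has a quadratic presentation.
\end{cor}

The bound on the genus is optimal in both parts of Theorem~\ref{thm:intro}, and in genus four the dimension of $W$ is optimal as well, see Remark~\ref{rem:optimal}.

We point out what is not proved here. If $X$ were projective, a general hyperplane section would be a complete surface in $M_\Gamma$ with fundamental group $\Gamma$. Our construction provides no ample line bundle on $X$. It therefore decides neither whether $\Gamma$ is a K\"ahler group for $g\geq 4$, nor whether a complete surface passes through a general point of $M_g$. It does show that the obstruction which settles the first question in genus three is absent in all higher genera, for every finite index subgroup and every variation.

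\subsection*{Outline of the paper}
Section~\ref{sec:back} collects what we need about compactified moduli spaces, contractions and weights. It ends with the semistability of the Hodge bundle, which we derive from the stability of the associated Higgs bundle.

Theorem~\ref{thm:intro} is proved in Section~\ref{sec:main}. The difficulty is that the boundary divisors $\Delta_0$ and $\Delta_1$ meet, and each of them contributes positively to the normal bundle of the boundary along the other. Semistability yields a degree inequality along $\Delta_1$, Proposition~\ref{prop:inequality}, which is strong enough to make a suitable combination of the boundary divisors negative on all of them at once. We then contract the boundary, and purity follows from the decomposition theorem.

\section{Background material}
\label{sec:back}

This section fixes notation and states the results from the literature that enter the proof. The semistability statements at its end are the main input for Section~\ref{sec:main}.

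\subsection{Compactified moduli spaces of curves}
\label{sec:moduli}
Our general references are \cite{HM98} and \cite{ACG11}. We write $\cM_g\subset\ol\cM_g$ for the stacks of smooth and of stable curves, and $M_g\subset\ol M_g$ for their coarse spaces. The boundary $\partial\ol M_g$ is the union of the divisors $\Delta_0,\dots,\Delta_{\lfloor g/2\rfloor}$. The corresponding divisors $\delta_i$ on the stack are viewed as effective $\bQ$-Cartier divisors on $\ol M_g$ with support $\Delta_i$. We denote by $\bE$ the Hodge bundle and by $\lambda$ its determinant.

The Torelli map extends to a morphism
\[t\colon \ol M_g\longrightarrow A_g^*\]
to the Satake compactification of the moduli space of principally polarized abelian varieties. It sends a stable curve to the product of the Jacobians of the components of its normalization, and it is injective on $M_g$. We fix an embedding $A_g^*\subset\bP^r$ by modular forms, so that $t^*\cO(1)$ is a positive multiple of $\lambda$. For $g\geq 3$ one has
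\begin{equation}
\label{eq:dimensions}
\dim t(\Delta_1)=3g-5,\qquad \dim t(\Delta_i)=3g-6\quad\text{for } i\neq 1.
\end{equation}

We will use three kinds of surfaces in the boundary. The following formulas are special cases of the pull-back formulas for the gluing maps, see \cite[Sect.~3]{AC98}.

\begin{reminder}
\label{reminder}
Let $g\geq 4$ and $h:=g-1$. In each of the following cases, the classes $\delta_j$ that are not listed pull back to zero, and $\equiv$ denotes numerical equivalence.
\begin{enumerate}
\item[(a)] Let $C$ be a smooth curve of genus $h$. The fibre of $\ol\cM_{h,2}\to\ol\cM_h$ over $C$ is $C\times C$, and identifying the two marked points gives $\sigma_0\colon C\times C\to\Delta_0$. If $F_1,F_2$ are fibres of the two projections and $\Delta_C$ is the diagonal, then
\[\sigma_0^*\delta_0\equiv-(2h-2)(F_1+F_2)-2\Delta_C,\qquad \sigma_0^*\delta_1\equiv\Delta_C.\]
\item[(b)] Let $B$ be a smooth projective curve carrying a smooth family $f\colon S\to B$ of curves of genus $h$, and a family of stable one-pointed curves of genus one whose Hodge bundle has degree $\ell$. Attaching the genus one curve over $f(x)$ at the point $x\in S$ gives $\sigma_1\colon S\to\Delta_1$. If $F$ is a fibre of $f$ and $\omega_f$ is the relative canonical class, then
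\[\sigma_1^*\delta_0\equiv 12\,\ell F,\qquad \sigma_1^*\delta_1\equiv-\omega_f-\ell F.\]
\item[(c)] Let $2\leq i\leq g/2$ and let $C_1,C_2$ be smooth curves of genera $i$ and $g-i$. Joining them at one point gives $\sigma_i\colon C_1\times C_2\to\Delta_i$, and
\[\sigma_i^*\delta_i\equiv-K_{C_1\times C_2}.\]
\end{enumerate}
\end{reminder}

The topology of our threefolds is controlled by the Lefschetz theorem in the following form. It is obtained from the case of a hyperplane by induction, using Veronese embeddings.

\begin{theorem}[{\cite[Part~II, Sect.~1.2]{GM88}}]
\label{thm:lefschetz}
Let $U$ be a smooth connected variety of dimension $N$ with a quasi-finite morphism to $\bP^r$. Let $W\subset U$ be the preimage of the intersection of $N-n$ general hypersurfaces of given degrees, where $n\geq 1$. Then $W$ is smooth and connected of dimension $n$, and $\pi_k(W)\to\pi_k(U)$ is bijective for $k<n$ and surjective for $k=n$.
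\end{theorem}

\subsection{Contractions and weights}
\label{sec:weights}
We will contract the boundary by means of Grauert's criterion.

\begin{theorem}[{\cite[\S 3]{Gra62}, \cite{Fuj75}}]
\label{thm:grauert}
Let $\ol W$ be a normal projective variety and let $D\subset\ol W$ be an effective Cartier divisor such that $\cO_D(-D)$ is ample. Then there are a normal compact complex space $X$ and a holomorphic map $\varphi\colon\ol W\to X$ that sends $D$ to a finite set $\Sigma$ and restricts to a biholomorphism $\ol W\setminus D\to X\setminus\Sigma$.
\end{theorem}

In this situation $X$ is Moishezon. Moreover, $\varphi$ is a projective morphism, since $\cO(-D)$ is ample on its fibres.

From Saito's theory \cite{Sai88}, \cite{Sai90} we need the following facts about a variation $\bV$ of weight $w$ on a smooth quasi-projective variety $W$.
\begin{itemize}
\item The groups $H^k(W,\bV)$ carry mixed Hodge structures which are functorial for pull-back.
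\item For any projective compactification $\ol W$, the intersection cohomology $\IH^k(\ol W,\bV)$ is pure of weight $w+k$, and the restriction to $H^k(W,\bV)$ is a morphism of mixed Hodge structures.
\item The decomposition theorem holds for the direct image of the intersection complex $\IC_{\ol W}(\bV)$ under a projective morphism of complex spaces, see \cite[Sect.~5.3]{Sai88}.
\end{itemize}
The next lemma is a well-known consequence. For constant coefficients the argument goes back to Goresky and MacPherson \cite{GM82}.

\begin{lemma}
\label{lem:purity}
In the setting of Theorem~\ref{thm:grauert}, assume that $W:=\ol W\setminus D$ is smooth of dimension $n$, and let $\bV$ be a variation of weight $w$ on $W$. Then $H^k(W,\bV)$ is pure of weight $w+k$ for all $k<n$.
\end{lemma}
\begin{proof}
We normalize intersection complexes so that they restrict to $\bV$ in degree zero on $W$. Let $j\colon W\to X$ be the inclusion. Since $\Sigma$ is finite, we have $\IC_X(\bV)=\tau_{\leq n-1}Rj_*\bV$. Hence $\IH^k(X,\bV)\to H^k(W,\bV)$ is an isomorphism for $k<n$.

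By the decomposition theorem, $R\varphi_*\IC_{\ol W}(\bV)$ is the direct sum of $\IC_X(\bV)$ and of a complex supported on $\Sigma$. The restriction map $\IH^k(\ol W,\bV)\to H^k(W,\bV)$ is therefore surjective for $k<n$. Its source is pure of weight $w+k$, and so is its target.
\end{proof}

\subsection{Semistability results}
\label{sec:semistability}
Let $Y$ be a smooth projective variety of dimension $n$ and let $H$ be a nef and big class on $Y$. The degree of a torsion-free sheaf $\cF$ is $\deg\cF:=c_1(\cF)\cdot H^{n-1}$, and $H$-semistability refers to the slope $\deg\cF/\rk\cF$. Our curves will be cut out by incomplete linear systems, so we use Langer's version of the restriction theorem.

\begin{theorem}[{\cite[Thm.~5.2 and Cor.~5.4]{Lan04}}]
\label{thm:langer}
Let $n\geq 2$ and let $\cF$ be an $H$-semistable vector bundle on $Y$, where $H$ is a nef and big divisor. Then for all sufficiently large $m$, the restriction of $\cF$ to a general member $Y'$ of any base point free subsystem of $|mH|$ is $H|_{Y'}$-semistable.
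\end{theorem}

Indeed, Langer's result applies to every normal member of $|mH|$ on which the Jordan--H\"older factors of $\cF$ remain torsion-free, and a general member of a base point free system has these properties.

Let now $h\geq 3$. We denote by $M_h[3]$ the moduli space of smooth curves of genus $h$ with a symplectic level three structure. It is a smooth variety with an action of $G:=\Sp_{2h}(\bZ/3)$, and the quotient stack is $\cM_h$. The normalization of $\ol M_h$ in $M_h[3]$ carries a family of stable curves, see \cite[Ch.~XVI]{ACG11}. We let $Y_h$ be a $G$-equivariant projective resolution of this normalization which is an isomorphism over $M_h[3]$. On $Y_h$ the class $\lambda$ is semiample and big.

\begin{prop}
\label{prop:semistable}
For $h\geq 3$, the Hodge bundle $\bE$ on $Y_h$ is $\lambda$-semistable.
\end{prop}
\begin{proof}
By \eqref{eq:dimensions}, the image of $Y_h\setminus M_h[3]$ in $A_h^*$ has dimension at most $3h-5$. All boundary divisors of $Y_h$ thus have degree zero, and the degree of a sheaf depends only on its restriction to $M_h[3]$. Note that $\deg\bE=\lambda^{3h-3}>0$.

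Suppose that $\bE$ is not semistable, and let $\cF\subset\bE$ be the maximal destabilizing subsheaf. It is saturated, has positive degree and rank less than $h$, and is $G$-invariant by uniqueness. Hence $\det\cF|_{M_h[3]}$ descends to a line bundle on the stack $\cM_h$. By \cite{AC87} we have $\Pic(\cM_h)=\bZ\lambda$, so $\deg\cF=m\deg\bE$ for an integer $m\geq 1$. The non-zero torsion-free sheaf $\cQ:=\bE/\cF$ therefore satisfies $\deg\cQ\leq 0$.

Let $T\subset Y_h$ be the preimage of the intersection of $3h-4$ general hyperplane sections of $A_h^*$. This smooth projective curve lies in $M_h[3]$ and avoids the locus where $\cQ$ is not locally free. By Theorem~\ref{thm:lefschetz}, the monodromy of the family of curves over $T$ has finite index in $\Sp_{2h}(\bZ)$, so it is irreducible over $\bC$. The associated Higgs bundle
\[\bigl(\bE|_T\oplus\bE^\vee|_T,\ \theta\bigr),\qquad \theta\colon\bE|_T\to\bE^\vee|_T\otimes\Omega_T^1,\]
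is consequently stable of degree zero, see \cite[Sect.~1 and~4]{Sim92}. But $\cQ^\vee|_T\subset\bE^\vee|_T$ is a non-zero subbundle of non-negative degree on which $\theta$ vanishes. This is a contradiction.
\end{proof}

The curves with an elliptic tail lead us to the following product. Let $Y_1$ be the compactified modular curve of level three, with its family of stable one-pointed curves of genus one, and set
\[Y:=Y_1\times Y_h,\qquad \dim Y=3h-2.\]
We write $\eta$ and $\lambda'$ for the pull-backs to $Y$ of the Hodge classes of the first and of the second factor, and $\bE'$ for the pull-back of the Hodge bundle of the second factor. The class $\eta+\lambda'$ is nef and big. Since $\eta^2=0$, we have
\begin{equation}
\label{eq:curveclass}
(\eta+\lambda')^{3h-3}=(\lambda')^{3h-3}+(3h-3)\,\eta\cdot(\lambda')^{3h-4}.
\end{equation}

\begin{cor}
\label{cor:product}
The bundle $\bE'$ is semistable with respect to $\eta+\lambda'$.
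\end{cor}
\begin{proof}
Let $\cF\subset\bE'$ be a subsheaf. We compare slopes for the two summands of \eqref{eq:curveclass} separately. The first summand computes a positive multiple of the degree on a general curve $Y_1\times\{y\}$, where $\bE'$ is trivial. The second computes a positive multiple of the $\lambda$-degree on a general fibre $\{b\}\times Y_h$, where $\bE'$ is semistable by Proposition~\ref{prop:semistable}. In both cases the slope of $\cF$ is at most that of $\bE'$.
\end{proof}

\section{The main result}
\label{sec:main}

From now on $g\geq 4$ and $h=g-1$. The proof of Theorem~\ref{thm:intro} has three steps. We first establish degree inequalities on the surfaces of Reminder~\ref{reminder}, then combine them to contract the boundary, and finally draw the Hodge-theoretic conclusions.

\subsection{The inequality}
\label{sec:inequality}

We begin with the choice of the hypersurfaces. Attaching the genus one curve defines a morphism from the universal curve of genus $h$ over $Y$ onto $\Delta_1$. Its composition with $t$ does not depend on the point of attachment, so it descends to a morphism
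\[\nu\colon Y\longrightarrow A_g^*\subset\bP^r,\]
and $\nu^*\cO(1)$ is a positive multiple of $\eta+\lambda'$. We call a smooth curve of genus $h$ \emph{good} if it is not hyperelliptic and, in the case $h=4$, its canonical model lies on a smooth quadric. Good curves form a dense open subset of $M_h$.

\begin{lemma}
\label{lem:choice}
There are positive integers $m_1,\dots,m_{3g-6}$ such that the intersection $\Lambda\subset\bP^r$ of general hypersurfaces of these degrees has the following properties.
\begin{enumerate}
\item The preimage $B:=\nu^{-1}(\Lambda)$ is a smooth connected projective curve contained in $Y_1\times M_h[3]$. The bundle $\bE'|_B$ is semistable, and
\begin{equation}
\label{eq:degrees}
\deg\bE'|_B=(3h-3)\,\ell,\qquad\text{where }\ell:=\deg\eta|_B>0.
\end{equation}
\item If $f\colon S\to B$ is the resulting smooth family of genus $h$, then $t^{-1}(\Lambda)\cap\Delta_1=\sigma_1(S)$.
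\item The set $t^{-1}(\Lambda)\cap\Delta_0$ is a finite union of surfaces $\sigma_0(C\times C)$ with $C$ good.
\item For $i\geq 2$, the set $t^{-1}(\Lambda)\cap\Delta_i$ is a finite union of surfaces $\sigma_i(C_1\times C_2)$ with $C_1$ and $C_2$ smooth.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $3g-6=3h-3=\dim Y-1$, so $B$ is a smooth connected curve by Bertini's theorem. Applying Theorem~\ref{thm:langer} repeatedly to the bundle of Corollary~\ref{cor:product}, we find degrees $m_i$ and hypersurfaces for which $\bE'|_B$ is semistable. Semistability is open in families, so the same holds for general hypersurfaces of these degrees. The class of $B$ is a positive multiple of \eqref{eq:curveclass}. Intersecting it with $\eta$ and with $\lambda'$, and using $\eta^2=0$ and $(\lambda')^{3h-2}=0$, gives \eqref{eq:degrees}.

A general $\Lambda$ avoids any given subvariety of dimension less than $3g-6$, and meets any given subvariety of dimension $3g-6$ in a finite set. By \eqref{eq:dimensions} in genus $h$, the image under $\nu$ of $Y_1\times(Y_h\setminus M_h[3])$ has dimension at most $1+(3h-5)=3g-7$. This proves (1).

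Every point of $\Delta_1$ comes from a point of the universal curve over $Y$. It lies in $t^{-1}(\Lambda)$ exactly when the corresponding point of $Y$ lies in $B$, which proves (2).

The surjection $\ol M_{h,2}\to\Delta_0$, composed with $t$, factors through the variety $\ol M_h$ of dimension $3g-6$. The preimage of $\Lambda$ in $\ol M_h$ avoids the complement of the locus of good curves, and it is then finite by the Torelli theorem. This proves (3). The same argument for $\ol M_{i,1}\times\ol M_{g-i,1}\to\Delta_i$ and the variety $\ol M_i\times\ol M_{g-i}$, again of dimension $3g-6$, proves (4).
\end{proof}

We fix such a $\Lambda$ and keep the notation of the lemma. The following inequality compares the relative canonical class of $S$ with the variation of the elliptic tail. The use of semistability to produce nef classes on a fibred surface is familiar from Xiao's method \cite{Xia87}. The argument with the Hodge index theorem is the classical lower bound for heights over function fields, cf.~\cite{Szp81}.

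\begin{prop}
\label{prop:inequality}
Every irreducible curve $Z\subset S$ satisfies
\[\omega_f\cdot Z\ \geq\ c_h\,\ell\,(F\cdot Z),\qquad\text{where } c_h:=\max\Bigl\{\frac{3(h-1)}{h},\ \frac{9}{h}\Bigr\}.\]
In other words, the class $\omega_f-c_h\ell F$ is nef.
\end{prop}
\begin{proof}
The claim is clear for fibres, so assume that $m:=F\cdot Z>0$. Let $Z'$ be the normalization of $Z$, which is a cover of $B$ of degree $m$.

The fibres of $f$ are smooth, so their canonical systems have no base points and the evaluation map $f^*(\bE'|_B)\to\omega_f$ is surjective. The pull-back of $\bE'|_B$ to $Z'$ is semistable, of slope $m(3h-3)\ell/h$ by \eqref{eq:degrees}. It has the pull-back of $\omega_f$ as a quotient, whence
\[\omega_f\cdot Z\ \geq\ \frac{3(h-1)}{h}\,\ell m.\]

For the second bound, let $f'\colon S\times_BZ'\to Z'$ be the base change and let $P$ be its tautological section. Then $\omega_{f'}\cdot P=\omega_f\cdot Z=-P^2$. Since $f'$ is smooth, Noether's formula and \eqref{eq:degrees} give $\omega_{f'}^2=12\,m\,(3h-3)\ell$. The class $\omega_{f'}-(2h-2)P$ has degree zero on the fibres, so the Hodge index theorem yields
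\[0\ \geq\ \bigl(\omega_{f'}-(2h-2)P\bigr)^2=36(h-1)\,\ell m-4h(h-1)\,\omega_f\cdot Z.\]
Thus $\omega_f\cdot Z\geq 9\ell m/h$.
\end{proof}

On the surfaces in $\Delta_0$ we need an upper bound for the diagonal. It comes from pencils on the curve, as in \cite{Kou93}. We set $s_h:=h$ for $h\neq 4$, and $s_4:=3$.

\begin{lemma}
\label{lem:diagonal}
If $C$ is a good curve of genus $h\geq 3$, then the class $s_h(F_1+F_2)-\Delta_C$ on $C\times C$ is nef.
\end{lemma}
\begin{proof}
The class has degree $2s_h+2h-2>0$ on the diagonal. Let $Z\neq\Delta_C$ be an irreducible curve, and choose $(x,y)\in Z$ with $x\neq y$.

We claim that there is a line bundle $L$ of degree $s_h$ with $h^0(L)=2$ and $h^0(L(-x-y))=0$. For $h\neq 4$, we have $h^0(K_C-x-y)=h-2$ because $C$ is not hyperelliptic, and we can take $L=K_C(-A)$ for a general effective divisor $A$ of degree $h-2$. For $h=4$, the curve $C$ is embedded in $\bP^1\times\bP^1$ with bidegree $(3,3)$. One of the two projections separates $x$ from $y$, and we take the corresponding trigonal pencil.

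If $u,v$ is a basis of $H^0(L)$, then the section $u\boxtimes v-v\boxtimes u$ of $L\boxtimes L$ vanishes on $\Delta_C$ but not at $(x,y)$. Its divisor minus $\Delta_C$ is effective, does not contain $Z$, and is numerically equivalent to $s_h(F_1+F_2)-\Delta_C$. This class therefore has non-negative degree on $Z$.
\end{proof}

\subsection{The contraction}
\label{sec:contraction}

We now choose a weight $a$ for the divisor $\delta_1$ according to the following table.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|ccc}
 & $c_h$ & $s_h$ & $a$\\
\hline
$h=3$ & $3$ & $3$ & $13/4$\\
$h=4$ & $9/4$ & $3$ & $15/4$\\
$h\geq 5$ & $3(h-1)/h\geq 12/5$ & $h$ & $25/7$
\end{tabular}
\end{center}
In all cases we have
\begin{equation}
\label{eq:weights}
a>2,\qquad a\,(1+c_h)>12,\qquad (a-2)\,s_h<2h-2.
\end{equation}
Indeed, the number $a(1+c_h)$ equals $13$ in the first row, equals $195/16$ in the second, and is at least $85/7$ in the third. The last inequality reads $15/4<4$, $21/4<6$ and $11h/7<2h-2$, respectively. We consider the effective $\bQ$-divisor
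\[E:=\delta_0+a\,\delta_1+\sum_{i\geq 2}\delta_i,\]
whose support is the whole boundary of $\ol M_g$.

\begin{prop}
\label{prop:ample}
The restriction of $-E$ to $t^{-1}(\Lambda)\cap\partial\ol M_g$ is ample.
\end{prop}
\begin{proof}
It is enough to show that $-\sigma_i^*E$ is ample on each of the finitely many surfaces listed in Lemma~\ref{lem:choice}. The maps $\sigma_i$ are then finite, and ampleness can be tested after a finite surjective morphism.

On $S$, Reminder~\ref{reminder} gives
\[-\sigma_1^*E\equiv a\,\omega_f+(a-12)\,\ell F=a\,(\omega_f-c_h\ell F)+\bigl(a(1+c_h)-12\bigr)\,\ell F.\]
The first summand is nef by Proposition~\ref{prop:inequality} and has positive degree on the fibres of $f$. The second is a positive multiple of $F$ by \eqref{eq:weights}. The sum thus has positive degree on every curve and positive square, so it is ample by the Nakai--Moishezon criterion.

On $C\times C$ we obtain
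\begin{align*}
-\sigma_0^*E&\equiv(2h-2)(F_1+F_2)-(a-2)\Delta_C\\
&=(a-2)\bigl(s_h(F_1+F_2)-\Delta_C\bigr)+\bigl(2h-2-(a-2)s_h\bigr)(F_1+F_2).
\end{align*}
By Lemma~\ref{lem:diagonal} and \eqref{eq:weights}, this is the sum of a nef class and an ample class.

Finally, for $i\geq 2$ the class $-\sigma_i^*E\equiv K_{C_1\times C_2}$ is ample, since both curves have genus at least two.
\end{proof}

\begin{rem}
The Hodge index bound in Proposition~\ref{prop:inequality} would not suffice on its own. For $g=10$ it would force us to take $a>6$, and then $\sigma_0^*E$ has negative square. On the other hand, it is the stronger of the two bounds for $g=4$, where we do use it.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:intro}\,(1)]
Let $p\colon M_\Gamma\to M_g$ be the natural finite map. The composition $t\circ p$ is quasi-finite, and we set
\[W:=(t\circ p)^{-1}(\Lambda),\]
where $\Lambda$ is general and as in Lemma~\ref{lem:choice}. By Theorem~\ref{thm:lefschetz}, $W$ is a smooth connected closed threefold in $M_\Gamma$, and $\pi_k(W)\to\pi_k(M_\Gamma)$ is bijective for $k\leq 2$ and surjective for $k=3$. In particular $\pi_1(W)\cong\Gamma$ and $\pi_2(W)=0$. As the hypersurfaces vary in a dense open subset of their parameter space, these threefolds cover a dense constructible subset of $M_\Gamma$.

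Let $\ol M_\Gamma$ be the normalization of $\ol M_g$ in $M_\Gamma$, and let $\ol W$ be the normalization of the closure of $W$ in $\ol M_\Gamma$. Then $\ol W$ is a normal projective variety with a finite morphism $q\colon\ol W\to\ol M_g$. The image of $q$ lies in $t^{-1}(\Lambda)$, and $q^{-1}(M_g)=W$. A suitable positive multiple $D$ of $q^*E$ is an effective Cartier divisor with support $\ol W\setminus W$, and $\cO_D(-D)$ is ample by Proposition~\ref{prop:ample}. Theorem~\ref{thm:grauert} now provides a normal compact Moishezon space $X$ and a finite set $\Sigma\subset X$ with $X\setminus\Sigma\cong W$.

It remains to see that every point $x\in\Sigma$ is singular. Choose a holomorphic disc in $\ol W$ that meets $D$ only at its centre, at a point lying over $x$. The corresponding family of smooth curves degenerates to a nodal stable curve. Its monodromy in $\Gamma$ thus has a power which is a non-trivial product of commuting Dehn twists. Hence every punctured neighbourhood of $x$ contains a loop that is non-trivial in $\pi_1(W)$, which is impossible at a smooth point of a threefold. So $W=X_\reg$.
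\end{proof}

\subsection{The purity statement}
\label{sec:purity}

We can now complete the proof of the main result and derive its corollary.

\begin{proof}[Proof of Theorem~\ref{thm:intro}\,(2)]
A mixed Hodge substructure of a pure Hodge structure is pure, so we may assume that $\Gamma$ is torsion-free. Let $W\subset\ol W$ and $D$ be as in the proof of part (1). Since the pair $(M_\Gamma,W)$ is $3$-connected, the restriction map
\[H^k(M_\Gamma,\bV)\longrightarrow H^k(W,\bV|_W)\]
is bijective for $k\leq 2$. It is a morphism of mixed Hodge structures, and hence an isomorphism of such. The right hand side is pure of weight $w+k$ by Lemma~\ref{lem:purity} with $n=3$.
\end{proof}

The passage from purity to quadratic presentations follows Morgan \cite{Mor78} and Hain \cite{Hai97}.

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
Let $\fraku$ be the Lie algebra of the prounipotent radical of the relative completion. Let $V_\alpha$ run through the irreducible representations of $R$, and let $\bV_\alpha$ be the associated variations. By \cite[Sect.~13]{Hai98}, $\fraku$ carries a mixed Hodge structure for which the natural maps
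\[H^k(\fraku)\longrightarrow\bigoplus_\alpha H^k(M_\Gamma,\bV_\alpha)\otimes V_\alpha^\vee\]
are morphisms of mixed Hodge structures, bijective for $k=1$ and injective for $k=2$. By Theorem~\ref{thm:intro}, the target is pure of weight $k$ for $k=1,2$. So $H_1(\fraku)$ is pure of weight $-1$ and $H_2(\fraku)$ is pure of weight $-2$.

The Lie algebra $\fraku_\bC$ is isomorphic to the completion of its weight graded Lie algebra. The latter has a minimal presentation with generators $H_1$ and relations $H_2$, see \cite[Sect.~5]{Hai97}. All relations are therefore quadratic.

The same argument applies to the Malcev Lie algebra of $\Gamma$, with constant coefficients and the mixed Hodge structure of \cite{Mor78}. This Lie algebra is thus quadratically presented, which means that $\Gamma$ is $1$-formal.
\end{proof}

\begin{rem}[Optimality]
\label{rem:optimal}
Part (2) of Theorem~\ref{thm:intro} is false for $g=3$. Otherwise the previous argument would give a quadratic presentation for the completion of $\Mod_3$ relative to $\Sp_6$, contradicting \cite{Hai15}.

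Concerning part (1), let $2\leq g\leq 5$, and let $W\subset M_\Gamma$ be any closed subvariety of dimension $n\geq 2$ that is the complement of a non-empty finite set $\Sigma$ in a normal compact complex space $X$. The local cohomology $H^n_\Sigma(X,\cO_X)$ is infinite dimensional: by means of a finite local projection to $\bC^n$ and the trace map, it contains $H^n_{\{0\}}(\bC^n,\cO)$ as a direct summand. Since $H^n(X,\cO_X)$ is finite dimensional, we get $H^{n-1}(W,\cO_W)\neq 0$. On the other hand, $M_g$ is covered by $g-1$ affine open subsets by \cite{FP12}, so $W$ is covered by $g-1$ Stein open subsets. It follows that $n\leq g-1$. Hence there is no threefold as in Theorem~\ref{thm:intro} for $g\leq 3$, and there is no such fourfold for $g=4$.
\end{rem}

\end{document}
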